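\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}

\newcommand{\NP}{\mathrm{NP}}
\newcommand{\id}{\mathrm{id}}

\title{Certifying taut foliations in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that deciding whether a closed oriented $3$-manifold admits a cooriented Reebless foliation is in $\NP$. On atoroidal manifolds, and in particular on hyperbolic ones, the existence of a taut foliation therefore has a certificate of polynomial size and can be decided in exponential time.
\end{abstract}
\maketitle

\section{Introduction}

Gabai \cite{Ga83} showed that a closed oriented irreducible $3$-manifold with positive first Betti number always carries a taut foliation. For rational homology spheres no such criterion is known, although the $L$-space conjecture \cite{BGW} predicts one. There is, however, a finite procedure:

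\begin{thm}[Agol--Li \cite{AL}]
There is an algorithm to decide whether a closed orientable $3$-manifold admits a Reebless foliation.
\end{thm}

\noindent This answered a problem of Gabai. On an atoroidal manifold Reebless foliations are taut, so it decides the existence of taut foliations there as well. The algorithm runs two open-ended searches side by side and comes with no bound on its running time. As far as we know, there is also no bound on the size of the certificates used in practice, which are Li's laminar branched surfaces \cite{Li} and Dunfield's foliar orientations \cite{Du}. Calegari \cite{Cal} asks for an effective procedure in the hyperbolic case. By contrast, the Thurston norm \cite{La} and fibredness \cite{Ba} are known to have certificates that can be checked in polynomial time. We prove that the same holds for foliations.

\begin{thm}\label{main}
The problem of deciding whether a closed oriented triangulated $3$-manifold admits a cooriented Reebless foliation is in $\NP$.
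\end{thm}

\noindent Almost all of the work goes into the following statement.

\begin{thm}\label{taut}
There is a polynomial time verifier for closed oriented triangulated $3$-manifolds $M$ with the following properties.
\begin{enumerate}
\item If it accepts a certificate, then $M$ admits a cooriented taut foliation.
\item If $M$ is atoroidal and admits a cooriented taut foliation, then it accepts a certificate of polynomial size.
\end{enumerate}
\end{thm}

\noindent The proof has three parts.
\begin{enumerate}
\item A foliation has trivial holonomy around each cell of a branched surface. We replace this equation by two inequalities, one for each of the contact structures that approximate the foliation. An inequality is witnessed by finitely many spiralling arcs, and a shortest collection of arcs is described by a few integers per cell.
\item A normal branched surface is small, but in general it is not coorientable, its exterior is not taut, and it carries tori. We repair all three defects and show that whatever becomes large in the process is confined to discs and annuli.
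\item These discs and annuli need not be written down. It is enough to certify that \emph{some} disjoint discs and annuli with the same boundaries exist.
\end{enumerate}

The first part rests on the approximation theorem of Eliashberg and Thurston \cite{ETh} and its converse, due to Massoni \cite{Ma}. Describing contact structures by holonomy inequalities on cells goes back to Colin \cite{Col} and, for branched surfaces, to Oertel and \'Swi\k{a}tkowski \cite{OS}. To produce the inequalities from a lamination we use Bowden's device \cite{Bo} of blowing up leaves in order to create attracting holonomy. Our shortening of arcs is a combinatorial version of the normalisation of Colin, Giroux and Honda \cite{CGH}. Related arguments appear in \cite{CW}, and Massoni and Zung \cite{MZ} use contact pairs to study foliations transverse to a fixed flow. The second part starts, as does \cite{AL}, from Gabai's normal form theorem. The third adapts the least weight argument of Jaco and Oertel \cite{JO}.

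\subsection*{Outline of paper:} Section \ref{sec_prelim} collects the results that we quote. The three parts above occupy Sections \ref{sec_helix}, \ref{sec_small} and \ref{sec_span}. The theorems are proved in Section \ref{sec_proof}, and Section \ref{sec_disc} discusses consequences and what remains open.

\medskip
\noindent{\bf Conventions:} The manifold $M$ is closed, connected and oriented, and is given by a triangulation, which we may take to be simplicial. It is \emph{atoroidal} if it contains no embedded incompressible torus. Foliations are cooriented and of class $C^0$ unless they are said to be smooth. A closed curve is \emph{essential} if it is not null-homotopic in $M$. ``Polynomial'' and ``exponential'' refer to the size of the input.

\section{Laminations and branched surfaces}\label{sec_prelim}

\subsection*{Normal laminations}
\begin{thm}[Gabai]\label{normal}
If a triangulated atoroidal manifold $M$ admits a taut foliation, then it admits one that has a normal lamination as a minimal set.
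\end{thm}

\noindent By \cite[Theorem 4.4]{Ga99}, which refines \cite{Br}, one reaches a normal lamination by splitting leaves, evacuating a taut sutured manifold and isotoping. The complement can then be foliated again. This is how the theorem is used in \cite[\S5]{AL}.

Whenever the letter $\lambda$ appears, $M$ is an atoroidal rational homology sphere and $\lambda\neq M$ is a minimal set of a taut foliation. Then $\lambda$ has no compact leaves and its transversals are Cantor sets. By Novikov's theorem $M$ is irreducible and aspherical, and the leaves lift to properly embedded separating planes in $\widetilde M$. For lifted leaves we write $L<L'$ if the positive side of $L'$ is properly contained in that of $L$. A path that crosses $\widetilde\lambda$ only positively meets the leaves in increasing order.

\begin{thm}[Thurston]\label{thurston}
Let $R$ be a compact subsurface of a union of leaves of a taut foliation of a rational homology sphere, oriented by the foliation, whose boundary curves are essential. Then $\chi(S)\le\chi(R)$ for every embedded oriented surface $S$ without sphere components such that $\partial S=\partial R$.
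\end{thm}

\noindent This is the relative form of Thurston's inequality \cite[\S3]{Th}, \cite[Chapter 10]{CC}. The usual general position argument takes place in the complement of $\partial R$, because no disc in a leaf contains an essential curve.

\subsection*{Branched surfaces}
Branched surfaces are generic, and we follow the terminology of \cite{GO}. We write $N$ for a fibred neighbourhood of $B$, with horizontal and vertical boundary $\partial_hN$ and $\partial_vN$, and $E$ for the exterior of $N$. The components of $\partial_vN$ are the \emph{sutures}.

Suppose that $B$ is cooriented. The three sectors along a branch arc are then called \emph{thick}, \emph{upper} and \emph{lower}. The exterior is a sutured manifold, where the fibres point out of $E$ along $R_+$ and into $E$ along $R_-$. The \emph{dual graph} has a vertex for each component of $E$ and a directed edge for each sector. If no edge leaves a set of vertices, then the edges entering it form a closed carried surface. So \emph{the dual graph is strongly connected if $B$ carries no closed surface}.

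When $B$ fully carries $\lambda$, we arrange that $\partial_hN\subset\lambda$. A \emph{gap} is a component of the metric completion of $N\setminus\lambda$. It is an $I$-bundle, whose horizontal boundary components are its \emph{sides}. Every compact gap meets a suture, so there are finitely many. A gap is \emph{trivial} if it is compact and contains no essential curve. It is \emph{incoherent} if the coorientations of $\lambda$ at the two ends of a fibre are opposite. Incoherent gaps are compact, since a non-compact gap has arbitrarily short fibres.

\begin{defn}
A branched surface that fully carries $\lambda$ is {\bf clean} if it has no trivial gap and no incoherent gap. It is then cooriented by $\lambda$.
\end{defn}

\begin{lem}\label{clean}
Let $B$ be clean.
\begin{enumerate}
\item A disc in a leaf whose boundary lies in $\partial_hN$ is contained in $\partial_hN$.
\item The exterior $E$ is irreducible. A component with a null-homotopic suture is a ball with a single suture. We call it a {\bf bubble}.
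\item On each component of $E$ we have $\chi(R_+)=\chi(R_-)$.
\end{enumerate}
\end{lem}
\begin{proof}
A side of a gap that meets the interior of the disc in (1) is contained in the disc, which would make the gap trivial. A sphere in $E$ bounds a ball in $M$ that contains no leaf, so $E$ is irreducible. By (1), both boundary curves of a null-homotopic suture bound discs in $\partial_hN$, and (2) follows. Part (3) is clear for bubbles. For the other components apply Theorem \ref{thurston} to $R_+$ and to $R_-$.
\end{proof}

\subsection*{Producing foliations}
\begin{thm}[Gabai \cite{Ga83}, Theorems 4.2 and 5.1]\label{sutured}
Let $E$ be a connected taut sutured manifold with annular sutures such that every component of $R_\pm$ has non-empty boundary. Then $E$ has a smooth foliation which is tangent to $R_\pm$ and restricts to a suspension on each suture. Every point lies on a positive transversal from $R_-$ to $R_+$, and such transversals join every component of $R_-$ to every component of $R_+$.
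\end{thm}

\noindent The last assertion is read off from the construction. The hierarchy cuts along connected non-separating surfaces, so it ends in a connected product, where the assertion is clear. It survives each step back, which glues two pieces of the boundary together and adds foliated collars.

\begin{thm}[Eliashberg--Thurston, Massoni]\label{pair}
Let $\eta_+$ and $\eta_-$ be smooth positive and negative confoliations on a rational homology sphere $M$. If every point lies on a closed curve positively transverse to both, then $M$ admits a taut foliation.
\end{thm}
\begin{proof}
Add up divergence free vector fields supported near finitely many of these curves, to obtain one that is positively transverse to $\eta_\pm$ everywhere. It is also transverse to close contact approximations of $\eta_\pm$, which exist by \cite[Theorem 2.4.1]{ETh}. These form a taut contact pair, and such a pair yields a taut foliation \cite{Ma}.
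\end{proof}

\subsection*{Known certificates}
For compact orientable triangulated $3$-manifolds the following properties are in $\NP$:
\begin{itemize}
\item being a ball, or being $S^2\times S^1$ \cite{Iv};
\item being Seifert fibred with non-empty boundary and given Seifert data \cite{Ja};
\item having incompressible boundary \cite{La};
\item if the boundary is toroidal or empty, being irreducible with $b_1>0$, and having a given Thurston norm on a given class \cite{La}.
\end{itemize}
We also use the following consequence of \cite{AHT}; see \cite[\S9]{La}. Let $\Sigma$ be a normal surface, written in binary, with polynomially many components of polynomially bounded Euler characteristic. Then one can find the topological types of its components in polynomial time. In polynomial time one can also triangulate the manifold cut along $\Sigma$, keeping track of simplicial boundary curves that miss $\Sigma$.

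\section{Helices}\label{sec_helix}

Let $B$ be cooriented. Fix a cell decomposition of $B$ whose closed cells are embedded and whose $1$-skeleton contains the branch locus. We require that the number of sides of a cell and the valence of a vertex are bounded by a universal constant.

Over each $2$-cell $C$ lies a \emph{box} $C\times I\subset N$. Over an ordinary edge the side of the box is a single rectangle, called a \emph{wall}. Over a branch edge the side of the thick box consists of a lower wall, a piece of a suture and an upper wall. Every wall is shared by two boxes, whose boundary orientations cross it in opposite directions. A wall is \emph{lowest} for $C$ if it meets the bottom of the box, and \emph{highest} if it meets the top.

A \emph{right-handed helix} for $C$ is an embedded arc in the side of its box which is transverse to the fibres, misses $\partial N$, and begins and ends over vertices. It must run at least twice around $\partial C$ in the positive direction, rising as it goes. It crosses walls in \emph{steps}, and a \emph{turn} is a sequence of steps that goes around once.

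\begin{defn}
A {\bf right-handed system} consists of disjoint right-handed helices, one for each $2$-cell, with the following properties.
\begin{enumerate}
\item[(H1)] The first turn of each helix crosses only lowest walls, and the last turn only highest walls.
\item[(H2)] The first step of each helix lies below all other steps in its wall, and the last step lies above all other steps in its wall.
\item[(H3)] Draw an arrow $C\to C'$ if the first step for $C$ crosses a wall that is shared with $C'$ and is lowest for $C'$. These arrows form no cycle. The same holds for last steps and highest walls.
\end{enumerate}
{\bf Left-handed} systems are defined by reversing the direction around all cells.
\end{defn}

\subsection*{Short systems}
\begin{prop}\label{helixNP}
The existence of a right-handed (or left-handed) system is in $\NP$.
\end{prop}
\begin{proof}
Take a system with the fewest steps. Suppose that two steps of one helix, a turn apart, cross the same wall with no step of the neighbouring helix between them. If neither belongs to the first or last turn, we replace both, and the part of the helix between them, by a single step from the start of the lower to the end of the upper. This preserves (H1)--(H3) and contradicts minimality. So in each wall the steps of the two helices alternate, with a bounded number of exceptions.

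Such a system is described by the walls of the first and last steps and by boundedly many integers for each cell and wall. These record the length of each helix, the moments at which it changes from a lower wall to an upper one, and the exceptions to alternation. We guess the walls and check (H3). The integers must give the correct number of steps in each wall and satisfy (H1) and (H2). These are linear conditions.

The integers prescribe a linear order on each vertical side of each wall. The objects ordered are the endpoints of the steps and the suture intervals adjoining the wall. The helices can be drawn if and only if, in each fibre over a vertex, these orders and the given order of the suture intervals have a common linear extension. This means that they generate no cycle. A shortest cycle uses each of the boundedly many orders at most once, and each comparison is expressed by a formula of bounded length in Presburger arithmetic. The condition at a vertex is therefore also such a formula. By quantifier elimination it is a bounded Boolean combination of linear inequalities and congruences. If the conjunction of all these conditions has a solution, then it has one of polynomial bit length \cite{BT}.
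\end{proof}

\subsection*{From helices to foliations}
\begin{prop}\label{sound}
Let $B$ be a cooriented branched surface in a rational homology sphere $M$. Suppose that $B$ carries no closed surface, that $E$ is taut, and that there are systems of both handedness. Then $M$ admits a taut foliation.
\end{prop}
\begin{proof}
No component of $R_\pm$ is closed, so we can foliate $E$ by Theorem \ref{sutured}. The components of $R_\pm$ have free fundamental group. We can therefore continue the holonomy smoothly over an added collar, making it trivial near the outer boundary. Thus we may assume that the foliation is a product near $R_\pm$. Extend it, transversely to the fibres, over a neighbourhood of the fibres over the vertices.

Take a right-handed system, and foliate each wall smoothly so that the steps are leaves. Together with the foliation of the sutures, this defines a holonomy $h_C$ around the side of each box, equal to the identity near the ends. We adjust the walls so that $h_C\ge\id$ for all $C$.

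Let $x_0,\dots,x_m$ be the successive points of the helix of $C$ over vertices, and let $d$ be the number of sides of $C$. Base the holonomy on the fibre of $x_0$. Below $x_0$ we have $h_C=g\circ\phi$, where $\phi$ is transport across the wall of the first step. Since $g(x_1)=x_d>x_0$, we have $\phi(x_0)>g^{-1}(x_0)$. So we can change $\phi$ below $x_0$ in such a way that $\phi\ge g^{-1}$ there. By (H2) this disturbs no step, and now $h_C\ge\id$ below $x_0$.

By (H1), this inequality involves only the parts of the lowest walls for $C$ that lie below its first turn. If we treat $C$ before $C'$ whenever $C\to C'$, as (H3) allows, later changes do not destroy it. In the same way we obtain $h_C\ge\id$ above $x_m$. The changes at the top lie above all steps in their walls and those at the bottom lie below all steps, so by (H1) they do not interfere. The inequality $h_C(x)\ge x$ is preserved when $x$ is transported along the side of the box, and transport takes $x_0$ to $x_m$. Hence it holds everywhere.

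Thicken the foliation to a neighbourhood of the walls. There remains a copy of $D^2\times I$ in each box. The isotopy $(1-s)\id+sh_C$ is generated by a non-negative vector field, which we write as $v(\theta,z)\partial_z$ with $\theta\in\partial D^2$. Let $\rho(r)$ increase from $0$ near the centre to $1$ near the boundary. The form
$$\alpha=dz-\rho(r)\,v(\theta,z)\,d\theta,\qquad \alpha\wedge d\alpha=-\rho'v\,dz\wedge dr\wedge d\theta,$$
defines a negative confoliation with holonomy $h_C$. The group of compactly supported diffeomorphisms of an interval is contractible, so a fibre-preserving diffeomorphism matches it with the given foliation near the boundary.

We obtain a smooth negative confoliation $\eta_-$ on $M$, and a left-handed system gives a positive one $\eta_+$. Both agree with the foliation on $E$ and are transverse to the fibres of $N$. The dual graph is strongly connected. By Theorem \ref{sutured}, every point therefore lies on a closed curve made of fibres of $N$ and positive transversals in $E$. Now apply Theorem \ref{pair}.
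\end{proof}

\subsection*{From laminations to helices}
\begin{prop}\label{complete}
If $B$ is clean and carries no closed surface, then there are systems of both handedness.
\end{prop}
\begin{proof}
By symmetry it suffices to find a right-handed system.

\smallskip
\emph{Step 1: A loop with holonomy.} Let $U$ be a compact interval in a fibre, whose endpoints lie in $\lambda$ and whose interior meets $\lambda$. A \emph{copy} of $U$ is an interval obtained by sliding $U$ along leaves through a sequence of walls. Let $n_C$ be the largest number of disjoint copies in a fibre over $C$. These numbers satisfy the branch equations with error at most one. As $U$ shrinks to a point of a non-boundary leaf, their sum tends to infinity, because that leaf is non-compact. If they were always finite, then normalising and passing to a limit would give a non-zero non-negative solution of the branch equations. This is impossible, as $B$ carries no closed surface.

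So some $U$ has arbitrarily short copies. These accumulate at a point of $\lambda$, whose leaf meets the interior of $U$. Hence $U$ slides into its own interior, and some leaf $L_0$ has non-trivial holonomy in $\lambda$. The group $\pi_1(L_0)$ is generated by simple cycles of plaques. So there is a simple cycle $c_0$ whose holonomy moves points of $\lambda$ arbitrarily close to $L_0$ strictly towards $L_0$.

\smallskip
\emph{Step 2: Attracting intervals.} Each compact gap $K$ contains an essential simple cycle $c_K$, because $B$ is clean. We blow up leaves as in \cite{Bo}. Leaves have free fundamental group. Given an essential loop in a leaf $L$, we can therefore replace $L$ by a foliated band $L\times I$ in which the holonomy of the loop moves some point up, or down, as we wish. Insert such a band for $c_0$, and one on each side of each compact gap $K$ for $c_K$. If a leaf receives several bands, put that of $c_0$ furthest from the gaps. Then collapse every fibre of every gap to a point.

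The fibres of $N$ become intervals in which the sutures are points, and each wall now carries a homeomorphism between its two sides. Call such a choice of homeomorphisms a \emph{connection}. The present one has $h_C=\id$ for all $C$. We call the resulting closed curves in the interior of the side of a box \emph{levels}. Two levels are \emph{adjacent} if they share an arc in the interior of a wall.

By the choice of bands, the holonomy $g_c$ of each of our cycles $c$ maps a compact interval $U_c$ into its interior. For $c_K$ this interval runs from one band to the other across the collapsed gap. For $c_0$ it runs from the band to a nearby point of $\lambda$. We may assume that the intervals obtained by transporting the $U_c$ through the boxes of their cycles are pairwise disjoint.

Every level is joined to the interior of some $U_c$ by a chain of adjacent levels. For a compact gap this holds by construction. Any other level belongs to a leaf of $\lambda$, a band or a non-compact gap. It can be continued alongside a leaf of $\lambda$, and all such leaves are dense.

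\smallskip
\emph{Step 3: Strict inequalities.} Call a point in the side of a box \emph{strict} if $h_C$ moves it up. We change the connection so that all interior points are strict, keeping $h_C\ge\id$ throughout.

For each cycle $c$ choose a homeomorphism $\psi$ of $U_c$ that moves every interior point up and moves $g_c(U_c)$ entirely above itself. Then $\psi>g_c\psi g_c^{-1}$ on the interior of $U_c$, where the right hand side is extended by the identity. Compose the map of each wall crossed by $c$ with the transported copy of $\psi$, so that the box being left gains $\psi$ and the box being entered gains $\psi^{-1}$. These changes cancel in all boxes of the cycle but the first. There the holonomy becomes a product of $\psi$ and $g_c\psi^{-1}g_c^{-1}$, so the interior of $U_c$ is strict.

Strictness can be spread, as in \cite{ETh}. Suppose that an open set of interior points of a wall is strict for one of its boxes. Change the wall map on this set in favour of the other box, by so little that the set remains strict for the first. It is then strict for both. Do this first along the cycles $c$. From then on the connection differs from the original one only at points that are strict for both boxes, so the non-strict points form a union of original levels. Each further round of spreading over all walls makes strict every level that is adjacent to a strict one.

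Every component of $\partial_hN$ has boundary. So we can select a lowest wall for each cell in such a way that, following the selected walls, one eventually enters a thick box through an upper wall. Select highest walls similarly. Levels near the bottom or top of a box are thus joined, by chains of bounded length, to levels near a suture. By Step 2 and compactness, all levels are strict after finitely many rounds.

\smallskip
\emph{Step 4: The helices.} Choose in the side of each box an orbit of the connection that misses the sutures, so that these orbits are pairwise disjoint. Each spirals from the bottom of its box to the top and accumulates nowhere else. Cut it off at steps in its selected walls, treating $C'$ before $C$ whenever $C\to C'$. When we come to cut the lower end for $C$, the neighbouring orbit does not accumulate at the bottom of the selected wall. So by cutting low enough we obtain (H1) and (H2), and similarly at the top. Property (H3) holds by the selection of walls.
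\end{proof}

\section{Small branched surfaces}\label{sec_small}

\begin{lem}\label{cyclic}
The sides of an incoherent gap have cyclic or trivial image in $\pi_1(M)$.
\end{lem}
\begin{proof}
We may assume that the sides contain an essential curve. Cap off their null-homotopic boundary curves by discs in the leaves, obtaining a surface $R$ with non-empty essential boundary and no disc components. As the gap is incoherent, $\partial R$ is the oriented boundary of a union of sutures. Theorem \ref{thurston} gives $\chi(R)\ge0$, so $R$ consists of annuli.
\end{proof}

\subsection*{Removing carried tori}
The next lemma plays the role of \cite[Lemma 4.1]{AL}, but it deletes sectors instead of splitting them.

\begin{lem}\label{slide}
Suppose that $B$ is clean and carries a closed surface. Then, after an isotopy, $\lambda$ is fully carried by a branched surface that is obtained from $B$ by deleting sectors and whose exterior has fewer components.
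\end{lem}
\begin{proof}
Let $T$ be a connected closed carried surface. It separates $M$, and the fibres cross it in one direction. By Lemma \ref{clean}(3), the vector field along the fibres extends over $E$ without zeros. The Poincar\'e--Hopf theorem then gives $\chi(T)=0$. The torus $T$ is compressible, so it bounds a solid torus or lies in a ball. In either case it bounds a region $V$ whose fundamental group has cyclic or trivial image in $\pi_1(M)$. After reversing the coorientation if necessary, the fibres cross $T$ into $V$. The components of $E$ in $V$ then contain a strongly connected set $\mathcal S$ of vertices that no edge of the dual graph leaves.

Fix $v\in\mathcal S$ and a lift $\tilde v$, and let $L_0$ be a leaf containing a component of $R_+$ of $\tilde v$. A directed loop that leaves $v$ through this component represents an element $g$ with $L_0<gL_0$. So no non-trivial element of the cyclic group fixes $L_0$. The sutures adjoining this component are therefore null-homotopic, and $v$ is a bubble.

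Now every directed loop at $v$ represents an element $g$ with $L_0<gL_0$. These elements are positive powers $h^m$ of a single generator $h$, and their exponents form a semigroup $\Gamma\subset\mathbb N$. Since $\Gamma$ contains all large multiples of its greatest common divisor,
\begin{equation}\label{cofinal}
h^{-m'}L_0<h^{-m}L_0\quad\text{whenever } m,m'\in\Gamma \text{ and $m'$ is large compared with } m.
\end{equation}

Let $D$ be the bottom disc of the bubble. Below it, $\lambda$ meets $N$ in discs parallel to $D$. Take the maximal such family. It exhausts the lamination over at least one sector that ends at $v$. Push the whole family up across the bubble. This is an isotopy of $\lambda$, which we perform in two halves if the family touches the top of the bubble. The sectors ending at $v$ lose the family at the top, and those starting at $v$ gain it at the bottom. If some exhausted sector is not a loop of the dual graph, then it is now empty. We delete all empty sectors and are done. Otherwise $\lambda$ is again fully carried by $B$, and we repeat.

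Suppose that this never stops. Let $L_n$ be the leaf containing the top of $\tilde v$ after $n$ moves. Each move exhausts a loop, so $L_n=h^{-m_n}L_0$ with $m_n\in\Gamma$ strictly increasing. Sectors that end at $\tilde v$ and are not loops never gain leaves. Hence, in the original position of $\lambda$, each of them meets all the leaves $L_1>L_2>\cdots$.

If $\mathcal S\neq\{v\}$, then one of these sectors is the last edge of a directed loop $g$ at $v$. All leaves over it are at least $g^{-1}L_0$, which contradicts \eqref{cofinal}. So $\mathcal S=\{v\}$, and the sectors in question form a closed carried surface. Over each of them the $L_n$ converge to a plaque. Two sectors that are adjacent in this surface lift to sectors that end either at the same lift of $v$, or at lifts which differ by a loop $g$. By \eqref{cofinal} the sequences $L_n$ and $g^{-1}L_n$ are interlaced, so the limit plaques fit together. They form a compact leaf of $\lambda$, a contradiction.
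\end{proof}

\subsection*{Confining the large part}
\begin{prop}\label{small}
Let $M$ be an atoroidal rational homology sphere with a taut foliation. Then there is a clean branched surface $B$ that carries no closed surface, and a compact neighbourhood $B_0\subset B$ of its branch locus, such that:
\begin{enumerate}
\item $B_0$ is simplicial in a subdivision of $M$ of polynomial size;
\item $B\setminus B_0$ consists of discs and of annuli with essential cores.
\end{enumerate}
\end{prop}
\begin{proof}
Take $\lambda$ from Theorem \ref{normal}. Identifying normal discs of the same type, and perturbing, gives a generic branched surface $B_1$ that fully carries $\lambda$ and has polynomially many cells. We alternate between two operations:
\begin{itemize}
\item split along all trivial and incoherent gaps, which makes the branched surface clean;
\item if it then carries a closed surface, apply Lemma \ref{slide}.
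\end{itemize}
The first does not increase the number of components of the exterior, and the second decreases it. So after polynomially many operations we reach a clean branched surface that carries no closed surface. Every intermediate branched surface is carried by $B_1$, and its cells are copies of cells of $B_1$. Their number may be huge. However, neither operation lengthens the branch locus, so only polynomially many cells meet it.

At each stage $\partial_hN$ is tiled by the two sides of the cells. We keep polynomially many of these tiles marked, in such a way that every component of the unmarked part has cyclic or trivial image in $\pi_1(M)$. At the start all tiles are marked. Before each operation we also mark the sides of all cells that meet the branch locus. Deleting sectors discards tiles and reglues others along the branch locus. Splitting adds the sides of gaps, and these are attached along marked tiles and have cyclic or trivial image by Lemma \ref{cyclic}. So the property persists, and each operation adds a number of marks that is bounded by one fixed polynomial.

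At the end let $B_0$ be a regular neighbourhood of the cells that have a marked side or meet the branch locus. It consists of polynomially many cells stacked over $B_1$, so it satisfies (1). Each component of $B\setminus B_0$ is parallel to a subsurface of a leaf with cyclic or trivial image. It is therefore planar, and either none or two of its boundary curves are essential.

It remains to fill in holes. Let $A\subset N$ be the vertical annulus over a null-homotopic component of $\partial B_0$. By Lemma \ref{clean}(1), its boundary curves bound discs in $R_+$ and $R_-$. The resulting sphere bounds a ball $\beta$. A lifted leaf meets a fibre of a lift of $A$ at most once. So it meets this lift in at most one circle, and its part in the lift of $\beta$ is the disc bounded by that circle. Thus $\lambda\cap\beta$ is a product family of discs.

If $\beta$ contains a component of $B_0$, replace $B\cap\beta$ by a single disc and remove these components from $B_0$. The new branched surface is clean, since each of its compact gaps contains an old compact gap. It carries no closed surface, since the new disc could be replaced by a disc of $\lambda\cap\beta$. The components of $B\setminus B_0$ still have cyclic or trivial image. After finitely many such steps every null-homotopic component of $\partial B_0$ bounds a disc of $B\setminus B_0$, and (2) holds.
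\end{proof}

\section{Spanning discs and annuli}\label{sec_span}

Let $W$ be a compact oriented triangulated $3$-manifold. Suppose that we are given disjoint oriented simplicial curves in $\partial W$, grouped into singletons and pairs. A \emph{spanning system} consists of disjoint properly embedded oriented surfaces: a disc bounded by each singleton and an annulus bounded by each pair. We do not claim that there is one of exponential weight. Instead we enclose the annuli in a small Seifert fibred submanifold.

\begin{prop}\label{span}
There is a polynomial time verifier with the following properties.
\begin{enumerate}
\item If it accepts a certificate, then there is a spanning system. Moreover, after cutting $W$ along the discs of this system, every boundary sphere that contains no paired curve bounds a ball.
\item It accepts a certificate of polynomial size if $W$ is irreducible, has a spanning system, and lies in an aspherical atoroidal rational homology sphere $M$ in which the paired curves are essential.
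\end{enumerate}
\end{prop}
\begin{proof}
Subdivide, and replace each singleton by a parallel normal curve and each paired curve by the boundary of a regular neighbourhood. We can arrange that these normal curves together meet each edge at most once. The certificate contains a normal surface $\Sigma$ with this boundary. It is to consist of discs for the singletons, together with the frontier of a Seifert fibred submanifold $Z$. The paired curves must be fibres of $Z$, and the components of $Z$ must have planar base.

\smallskip
\emph{Verification.} We cut along $\Sigma$ and check the discs. The required balls are certified by \cite{Iv}. For each component $Z'$ of $Z$, drill out a pushed-in copy of each paired curve that it contains. Using \cite{Ja}, certify that the result is Seifert fibred over a planar base. It has at least three boundary components. So the annulus from each drilled torus to its paired curve is essential and not horizontal, and hence is vertical. The meridians of the drilled tori meet the fibres once. Thus $Z'$ is Seifert fibred over a planar base, with the paired curves as fibres.

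The fibre is non-zero in $H_1(Z';\mathbb Q)$. By linear algebra we orient all fibres coherently, and check that the two curves of each pair lie in the same $Z'$ and have opposite orientations. This orients the base, and so gives a cyclic order to the paired curves on each boundary torus. The pairing now defines a ribbon graph with a vertex for each such torus. We check that all its components have genus zero. This is exactly the condition for the pairs to be joined by disjoint arcs in the base. The vertical annuli over these arcs complete the spanning system, which proves (1).

\smallskip
\emph{Choice of $\Sigma$.} Assume the hypotheses of (2). Consider all systems of discs for the singletons, together with Seifert fibred submanifolds $Z$ disjoint from them, such that:
\begin{itemize}
\item $Z\cap\partial W$ is the chosen neighbourhood of the paired curves, which are fibres, and every component of $Z$ meets $\partial W$;
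\item $Z$ contains disjoint vertical annuli that span the pairs.
\end{itemize}
A neighbourhood of the given annuli is an example. Let $\Sigma$ be the union of the discs and the frontier of $Z$. Choose it to have least weight, and subject to this the fewest components.

The frontier annuli are incompressible, because the fibres are essential. A compressible frontier torus would bound a solid torus outside $Z$ whose meridian is not a fibre, and we could add this solid torus to $Z$. So $\Sigma$ is incompressible, and we may take it to be normal. No three frontier tori are parallel, since each adjoins a component of $Z$ that reaches $\partial W$. By Kneser--Haken finiteness their number $\tau$ is linearly bounded.

The base of each component of $Z$ is planar. Positive genus is excluded by $b_1(M)=0$. A non-orientable base would give a Klein bottle, and the boundary of its neighbourhood would bound a solid torus in $M$. Then $\pi_1(M)$ would be virtually cyclic, which is impossible. The ball certificates exist because $W$ is irreducible. It remains to bound the weight of $\Sigma$.

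\smallskip
\emph{The weight bound.} We claim that $\Sigma$ is not a normal sum $\Sigma_0+kT$, with $T$ closed, connected and two-sided, if $k\ge\tau+10$. Suppose that it is. Each curve of $\Sigma_0\cap T$ gives a stack of $k$ exchange annuli. Away from the ends of the stack, these run vertically between parallel normal discs. If a cut and paste along such an annulus makes a surface turn back on itself, we say that it has a \emph{fold}. A fold produces an arc in a face with both ends on one interior edge, so the weight can then be reduced by an isotopy.

Suppose first that some curve of $\Sigma_0\cap T$ is not null-homotopic in $W$. Its exchange annuli end on the frontier of $Z$ and lie alternately inside and outside $Z$. Choose one, $A$, in the middle of the stack and outside $Z$. Each curve of $\partial A$ also bounds an exchange annulus $A'$ inside $Z$.

We show that this curve is a fibre. This is clear on a frontier annulus. On a frontier torus, if it is not a fibre, then $A'$ is not vertical. It is not horizontal either, as it misses $\partial W$. So $A'$ is parallel to an annulus in that torus. Replacing the latter by $A'$ is an isotopy of $\Sigma$ that either creates a fold or subtracts a closed normal surface. Both contradict minimality.

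We can therefore add a neighbourhood of $A$ to $Z$. The new frontier has the same weight and has a fold. This again contradicts minimality.

So all curves of $\Sigma_0\cap T$ are null-homotopic. Let $c$ and $c'$ bound a vertical exchange annulus, and let $D_c,D_{c'}\subset\Sigma$ be the discs that they bound. Unless $D_c\subset D_{c'}$, replacing $D_c$ by the annulus and a copy of $D_{c'}$ is an isotopy. It creates a fold if the two discs leave the annulus on opposite sides. The same holds with $c$ and $c'$ interchanged. By minimality, the two discs leave on the same side and have equal weight $w$. (If one contains the other, use the replacement of the larger by the smaller.)

Now consider one of the middle copies of $T$. It is cut into patches $P$, which lie in $\Sigma$ and have null-homotopic boundary curves. Unless $P$ is a torus of $\Sigma$ with discs removed,
$$w(P)=\sum_{c\subset\partial P}\pm\, w(D_c),$$
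with a plus sign when $D_c$ lies on the side of $P$. At each exchange annulus the two adjacent patches of this copy leave on opposite sides. Summing over the patches, all terms cancel and $w(T)=0$, which is absurd. So every middle copy has a patch that is a torus of $\Sigma$ with discs removed. Different copies need different tori, and there are more than $\tau$ middle copies. This proves the claim.

Write $\Sigma$ as a sum of fundamental surfaces. The number of summands with boundary is at most the length of $\partial\Sigma$. By the claim, applied to the double in the one-sided case, each closed fundamental surface has polynomially bounded multiplicity. The number and the weights of fundamental surfaces are at most exponential in a polynomial \cite{HLP}. So $\Sigma$ can be written with polynomially many bits.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{taut}}\label{sec_proof}

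We begin with Theorem \ref{taut}. The first Betti number can be computed in polynomial time. If it is positive, then by the theorems of Novikov and Gabai $M$ has a taut foliation if and only if it is irreducible or is $S^2\times S^1$. Both conditions are in $\NP$. So assume that $M$ is a rational homology sphere.

\subsection*{Step 1: The certificate}
It has four parts.
\begin{enumerate}
\item[(C1)] A linear subdivision of $M$ with rational vertices, and in it a simplicial cooriented branched surface $B_0$ whose boundary misses its branch locus. This is checked on vertex links.
\item[(C2)] A grouping of the components of $\partial B_0$ into singletons and pairs, and a certificate from Proposition \ref{span} for the exterior $W$ of $B_0$. The curves are oriented so that spanning surfaces continue the coorientation of $B_0$.
\end{enumerate}
The verifier does not see the spanning annuli. It can nevertheless construct, as an abstract branched surface, the union $B$ of $B_0$ and a spanning system. It checks by linear programming that $B$ carries no closed surface, and chooses a cell decomposition as in Section \ref{sec_helix}.
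\begin{enumerate}
\item[(C3)] Certificates from Proposition \ref{helixNP} for systems of both handedness on $B$.
\end{enumerate}
The verifier also knows the abstract surfaces $R_\pm$. It discards those spheres in $\partial N$ that have a single suture and involve no spanning annulus. Let $R'_\pm$ be what remains of $R_\pm$, and let $\gamma$ be the link formed by the cores of the remaining sutures. This link is visible near $B_0$, so its exterior $X$ can be triangulated. The classes of $R'_\pm$ in $H_2(X,\partial X)$ are equal and are determined by their boundaries, since $b_1(M)=0$. The verifier checks that $R'_\pm$ have no disc components and that $\chi(R'_+)=\chi(R'_-)$.
\begin{enumerate}
\item[(C4)] If $\gamma\neq\emptyset$, certificates that $X$ is irreducible and that this class has Thurston norm $-\chi(R'_+)$.
\end{enumerate}

\subsection*{Step 2: An accepted certificate gives a foliation}
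By (C2) the branched surface $B$ is embedded in $M$, and the discarded spheres bound balls in $E$. We show that the union $E'$ of the other components of $E$ is taut. We may regard $E'$ as a submanifold of $X$ with its sutures on $\partial X$.

The surfaces $R'_\pm$ have no disc or closed components, and by (C4) they minimise the norm in $X$. Hence they also minimise it in $E'$. If $X$ were a solid torus, then $R'_+$ would have one boundary curve and positive complexity, while the norm vanishes. So $\partial X$ is incompressible. A compression of $R'_\pm$ would either lower the norm or give a compression of $\partial X$, so $R'_\pm$ are incompressible. A sphere in $E'$ bounds a ball in $X$. Every component of $R'_\pm$ reaches $\partial X$, so this ball lies in $E'$.

Thus $E$ is taut. By (C3) and Proposition \ref{sound}, $M$ admits a taut foliation.

\subsection*{Step 3: A foliation gives a certificate}
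Let $M$ be atoroidal with a taut foliation, and take $B_0\subset B$ from Proposition \ref{small}. This provides (C1). The components of $B\setminus B_0$ form a spanning system in $W$ with essential annuli. Cutting $W$ along them gives $E$, which is irreducible, so $W$ is irreducible. Proposition \ref{span} provides (C2).

The verifier's abstract branched surface is $B$. It carries no closed surface, and Proposition \ref{complete} provides (C3). By Lemma \ref{clean} the discarded spheres bound exactly the bubbles, all components of $\gamma$ are essential, and $\chi(R'_+)=\chi(R'_-)$. Since $M$ is irreducible and the components of $\gamma$ are essential, $X$ is irreducible. The norm of $[R'_+]$ is attained by a surface with the same boundary as $R'_+$ and with no sphere or disc components. By Theorem \ref{thurston} it equals $-\chi(R'_+)$. This provides (C4) and completes the proof of Theorem \ref{taut}.

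\subsection*{Step 4: Toroidal manifolds}
Taut foliations are Reebless, and on an atoroidal manifold the converse holds. A manifold with a Reebless foliation is irreducible or is $S^2\times S^1$. Every irreducible toroidal manifold has a cooriented Reebless foliation, by work of Gabai; see Step 2 in the proof of \cite[Theorem 5.2]{AL}. To prove Theorem \ref{main} it therefore remains to certify that a manifold is irreducible and toroidal.

Such a manifold contains an incompressible normal torus of exponential weight \cite{JT}. We cut along it and certify that the pieces are irreducible and have incompressible boundary \cite{La}. Conversely, these properties of the pieces imply that $M$ is irreducible and toroidal. \qed

\section{Consequences and discussion}\label{sec_disc}

Running through all certificates gives a bound for the problem solved by Agol and Li, in the cooriented case.

\begin{cor}
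Whether a closed oriented $3$-manifold with $t$ tetrahedra admits a cooriented Reebless foliation can be decided in polynomial space and in time $2^{t^{O(1)}}$. The same holds for cooriented taut foliations on atoroidal manifolds.
\end{cor}

Theorem \ref{taut} also shows that the $L$-space conjecture has consequences for complexity.

\begin{cor}
Suppose that the $L$-space conjecture holds for hyperbolic rational homology spheres. For these manifolds, not being an $L$-space and having left-orderable fundamental group can then both be certified in polynomial time.
\end{cor}

We have not settled the existence problem for \emph{taut} foliations on toroidal manifolds, which is raised in \cite[\S5]{AL}. The verifier of Theorem \ref{taut} is sound for them, but we do not know that a certificate exists. Atoroidality is used in Theorem \ref{normal}, where we cannot otherwise rule out that normalising creates torus leaves, and in Lemma \ref{slide}. Its use in Proposition \ref{span} only serves to keep the bases planar.

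Our certificates also say nothing about manifolds without foliations. A Heegaard Floer computation can show that none exists, but we know of no short witness.

\begin{prob}
Is the existence of a cooriented taut foliation on a hyperbolic $3$-manifold in $\mathrm{co}$-$\NP$?
\end{prob}

\end{document}
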